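\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\title{Polynomial and prescribed lawlessness growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{qu}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\A}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\maketitle

\begin{abstract}
We prove that the lawlessness growth of the first Grigorchuk group is $O(n^7)$. The previous upper bound was exponential, and Bradford conjectured that the growth is superpolynomial. We obtain a polynomial bound for every finitely generated regular branch group. The same method shows that the shortest law of the $n$-fold iterated wreath product of $C_p$ has length exponential in $n$, and proves a conjecture of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag. We also show that every unbounded nondecreasing function is equivalent to the lawlessness growth of a residually finite elementary amenable group, and to that of a torsion group. This answers a question of Bradford and Willis.
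\end{abstract}

\section{Introduction}

A group $\Gamma$ is \emph{lawless} if every nontrivial element $w$ of a free group takes a nontrivial value on some tuple from $\Gamma$. For finitely generated $\Gamma$, Bradford \cite{Brad} asked how long such a tuple has to be, in terms of the length of $w$. In this article we show that in Grigorchuk's group and its relatives polynomial length is enough, and we determine which answers can occur for groups in general.

\subsection{Statement of results}

Let $\Gamma$ be a lawless group with finite generating set $S$, and fix $k\geq 2$. The \emph{complexity} of $1\neq w\in F_k$ and the \emph{lawlessness growth} of $\Gamma$ are
\[
\chi_\Gamma^S(w)=\min\Big\{\sum_{i=1}^k |g_i|_S : w(g_1,\ldots,g_k)\neq e\Big\},
\qquad
\A_\Gamma^S(n)=\max_{1\leq |w|\leq n}\chi_\Gamma^S(w).
\]
For the first Grigorchuk group, \cite[Theorem 1.4]{Brad} gives
\[
n^{2/3}\ll \A_\Gamma^S(n)\ll \exp(Cn),
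\]
and it is conjectured there that $\A_\Gamma^S$ is superpolynomial. Our main result disproves this.

\begin{thm}\label{GrigThm}
The first Grigorchuk group $\Gamma$ satisfies $\A_\Gamma^S(n)\ll n^{\alpha}$, where
\[
\alpha=1+\frac{4\log 2}{\log(8/5)}<7.
\]
\end{thm}

Together with Bradford's lower bound, this shows that $\log \A_\Gamma^S(n)$ has order exactly $\log n$. If one does not ask for an explicit exponent, only the branching of the group is needed.

\begin{thm}\label{BranchThm}
For every finitely generated regular branch group $\Gamma$ there exists $C>0$ such that $\A_\Gamma^S(n)\ll n^C$.
\end{thm}

The method also applies to finite groups. For $p$ a prime, let $W_n(p)$ be the $n$-fold iterated wreath product of $C_p$, that is, the Sylow $p$-subgroup of $\Sym(p^n)$. It satisfies the law $x^{p^n}$. The length of its shortest law is asked for, when $p=2$, in \cite[Question 10.3]{Brad}, and the lower bound proved in that paper is linear in $n$. We show that the length is exponential.

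\begin{thm}\label{LawThm}
Every law for $W_n(p)$, in any number of variables, has length greater than $(5/3)^{n/4}$.
\end{thm}

With a smaller base of the exponential, a single random tuple serves for all words at once.

\begin{thm}\label{GirthThm}
Fix $p$ and $k$. With probability tending to $1$ as $n\to\infty$, a uniformly random $k$-tuple in $W_n(p)$ satisfies no nontrivial relation of length at most $2^{n/9}$.
\end{thm}

Our last result describes all possible lawlessness growth functions, up to the usual equivalence $\approx$ (see Section \ref{PrelSect}). Bradford showed that $\A_\Gamma^S$ is bounded exactly when $\Gamma$ contains $F_2$, that it can be arbitrarily slow for elementary amenable groups, and that it can be at least linear for torsion $p$-groups \cite[Theorems 1.1--1.3]{Brad}. In both of these classes, every unbounded growth type occurs.

\begin{thm}\label{SpecThm}
Let $p$ be a prime and let $f:\mathbb{N}\to\mathbb{N}$ be unbounded and nondecreasing. Each of the following classes contains a lawless group $\Gamma$ with $\A_\Gamma^S\approx f$:
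\begin{itemize}
\item[(i)] $3$-generated elementary amenable groups which are residually finite $p$-groups;
\item[(ii)] $4$-generated torsion $p$-groups.
\end{itemize}
\end{thm}

Free groups account for the bounded functions. Thus every nondecreasing function is equivalent to the lawlessness growth of a residually finite group, which answers \cite[Question 1.6]{BW}.

\subsection{Background and structure of the paper}

The closest precedent for Theorems \ref{GrigThm}--\ref{GirthThm} is the work of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag \cite{GHSSV}, which followed the study of random tree automorphisms by Ab\'ert and Vir\'ag \cite{AV}. They showed that a random Cayley graph of $G=W_n(p)$ has girth at least of order $\log\log|G|$ and at most of order $(\log|G|)^{\gamma}$, for some $\gamma<1$. Theorem \ref{GirthThm} raises their lower bound to a power of $\log|G|$.

The approach of \cite{GHSSV} is to rewrite a word $w$ at each level of the tree, in terms of the sections of the random generators. It is observed there that a \emph{closest} pair of equal letters becomes distinct at the next level with probability $1/2$, so that all letters are likely to be distinct after $O(|w|)$ levels. The authors conjectured that $O(\log|w|)$ levels suffice. We take the rewriting process and this observation from them. The new ingredient is an energy attached to the repeated letters of a word. We prove that the repetitions which cannot be separated at the next level carry at most one eighth of the energy, so the energy decays geometrically. Their conjecture follows (Remark \ref{ConjRmrk}).

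As for Theorem \ref{SpecThm}, Petschick \cite{Pet} constructed a torsion group whose lawlessness growth is at least a tower of exponentials of logarithmic height. Bradford and Willis \cite{BW} then produced elementary amenable groups of arbitrarily fast lawlessness growth. They also realized $f$ up to equivalence under regularity hypotheses: for some integer $M\geq2$, either $f(Mn)\geq Mf(n)$ for all $n$, or $f$ is surjective and $f(Mn)\leq Mf(n)$ for all $n$. Their groups are neither residually finite nor torsion. Ours are diagonal products of wreath products, a construction which goes back to B.H. Neumann \cite{Neu} and which we use in essentially the form of Brieussel and Zheng \cite{BZ}. Placing two generators far apart, in order to delay the appearance of a finite group, is the idea used in \cite{Brad}. Our lower bound follows \cite{BW} in substituting commutators into a law for the finite groups which have already appeared. We need no regularity of $f$ because our finite groups have power words as nearly shortest laws, and these can be combined at no cost.

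Section \ref{PrelSect} fixes notation. Section \ref{EnergySect} contains two combinatorial lemmas on the energy, which are applied to random tree automorphisms in Section \ref{RandomSect}. Theorems \ref{GrigThm} and \ref{BranchThm} are proved in Section \ref{GrigSect}, and Theorems \ref{LawThm} and \ref{GirthThm} in Section \ref{WreathSect}. Section \ref{SpecSect}, which depends only on Section \ref{PrelSect}, proves Theorem \ref{SpecThm}. We end with some questions.

\section{Preliminaries}\label{PrelSect}

We write $\mathbb{N}=\{1,2,\ldots\}$ and $[g,h]=g^{-1}h^{-1}gh$. Groups act on the right. For nondecreasing $f_1,f_2:\mathbb{N}\to\mathbb{N}$, the notation $f_1\preceq f_2$ means that $f_1(n)\leq Kf_2(Kn)$ for some $K\in\mathbb{N}$ and all $n$. We write $f_1\approx f_2$ if also $f_2\preceq f_1$. The class of $\A_\Gamma^S$ under $\approx$ is independent of $S$ and of $k\geq 2$ \cite[Remark 2.3 and Corollary 2.5]{Brad}.

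Let $X$ be a finite alphabet with $|X|\geq2$, and let $\T=X^\ast$ be the rooted tree of finite words over $X$. Its \emph{level} $t$ is $X^t$. The prefix of length $t$ of a vertex $u$ is denoted $u|_t$. The \emph{section} of $g\in\Aut(\T)$ at $v$ is the automorphism $z$ defined by $(vu)^g=v^gu^z$. In the other direction, for $z\in\Aut(\T)$ and $v\in X^\ast$, let $v\ast z$ be the automorphism which sends $vu$ to $vu^z$ and fixes every vertex not having $v$ as a prefix.

A group $\Gamma\leq\Aut(\T)$ is \emph{regular branch} if it is transitive on every level and has a finite-index subgroup $K$ such that $x\ast K\leq K$ for all $x\in X$. (Self-similarity is often included in the definition; we shall not need it.) See \cite{Grig} for background.

\section{The energy of a colouring}\label{EnergySect}

A \emph{colouring} is a function $\kappa$ on $\{1,\ldots,\ell\}$. An \emph{interval} is a nonempty set of consecutive integers in $\{1,\ldots,\ell\}$.

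\begin{defn}
A \emph{link} of $\kappa$ is a pair $(i,j)$, with $i<j$, of successive occurrences of one colour. Its \emph{length} is $j-i$ and its \emph{weight} is $(j-i)^{-4}$. The \emph{energy} $\En(\kappa)$ is the total weight of all links. An interval $I$ is \emph{saturated} for $\kappa$ if no colour occurs exactly once in $I$.
\end{defn}

A link is determined by either of its ends, so $\En(\kappa)\leq\ell$. We say that $\kappa'$ \emph{refines} $\kappa$ if $\kappa'(i)=\kappa'(j)$ implies $\kappa(i)=\kappa(j)$. In that case a link $(i,j)$ of $\kappa$ is \emph{cut} if $\kappa'(i)\neq\kappa'(j)$.

\begin{lem}\label{CutLem}
Suppose that $\kappa'$ refines $\kappa$, and that the cut links have total weight $\omega$. Then $\En(\kappa')\leq\En(\kappa)-\frac{15}{16}\omega$.
\end{lem}

\begin{proof}
The links common to $\kappa$ and $\kappa'$ have total weight $\En(\kappa)-\omega$. Let $(i,j)$ be any other link of $\kappa'$. Then $\kappa$ has links $(i,i')$ and $(j',j)$ with $i<i'\leq j'<j$, and both are cut. If their lengths are $d$ and $d'$, then by convexity
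\[
(j-i)^{-4}\leq(d+d')^{-4}\leq\tfrac{1}{32}\big(d^{-4}+(d')^{-4}\big).
\]
Each cut link arises at most once as $(i,i')$ and at most once as $(j',j)$. Hence these other links of $\kappa'$ have total weight at most $\omega/16$.
\end{proof}

The next lemma is the key estimate. A saturated interval contains many links which are short compared with the interval, and we charge the interval to these links.

\begin{lem}\label{SatLem}
Let $\kappa$ be a colouring of $\{1,\ldots,\ell\}$.
\begin{itemize}
\item[(i)] If $\{1,\ldots,\ell\}$ is saturated, then $\En(\kappa)\geq 8\ell^{-3}$.
\item[(ii)] If $\mathcal{I}$ is a family of saturated intervals with distinct left ends, then
\[
\sum_{I\in\mathcal{I}}|I|^{-4}\leq\tfrac18\En(\kappa).
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $I$ be a saturated interval with $M$ elements, in which $r$ colours occur. Then $r\leq M/2$, and exactly $M-r$ links have both ends in $I$. Their total length is the sum, over the $r$ colours, of the last position of that colour in $I$ minus the first. This is at most the sum of the $r$ largest elements of $I$ minus the sum of the $r$ smallest, which is $r(M-r)$. So $I$ contains at least $M/2$ links, and their mean length is at most $r\leq M/2$. By convexity their total weight is at least $(M/2)^{-3}$, which proves (i).

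Let $d$ run over the lengths of the links in $I$, with multiplicity. The same two facts give
\[
\sum_d(8M-12d)\geq\frac M2(8M-6M)=M^2.
\]
Dividing by $M^6$, and putting $h(x)=(8x-12)x^{-6}$, we obtain
\begin{equation}\label{ChargeEq}
|I|^{-4}\leq\sum_d d^{-5}\,h(|I|/d).
\end{equation}
Since $h'(x)=(72-40x)x^{-7}$, the function $H(x)=h(\max\{x,9/5\})$ is positive and nonincreasing on $(0,\infty)$, and $H\geq h$. Moreover
\[
\int_1^\infty H(x)\,dx=\frac45\,h\Big(\frac95\Big)+\int_{9/5}^\infty h(x)\,dx
=\Big(\frac{16}{27}+\frac23\Big)\Big(\frac59\Big)^4=\frac{21250}{177147}<\frac18.
\]

Now sum (\ref{ChargeEq}) over $I\in\mathcal{I}$, and consider the terms coming from one link $(i,j)$, of length $d$. An interval containing this link has left end $i+1-a$ for some $a\geq1$, and then has at least $d+a$ elements. Each value of $a$ occurs for at most one member of $\mathcal{I}$. The link therefore contributes at most
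\[
d^{-5}\sum_{a\geq1}H(1+a/d)\leq d^{-4}\int_1^\infty H(x)\,dx\leq\tfrac18d^{-4}.
\]
Summing over all links gives (ii).
\end{proof}

\section{Random automorphisms of rooted trees}\label{RandomSect}

\begin{defn}
Let $s\in\{0,1\}$. A finitely supported probability measure $\mu$ on $\Aut(\T)$ is \emph{$s$-spreading} if every element of $\supp(\mu)$ fixes level $s$ pointwise, and
\[
\mu\{z:u^z=u'\}\leq\tfrac12\quad\text{for all }u,u'\in X^{s+1}.
\]
\end{defn}

The case $s=1$ is included to improve the exponent for Grigorchuk's group. Set $\lambda_0=3/5$ and $\lambda_1=5/8$. For both values of $s$,
\begin{equation}\label{LambdaEq}
\frac{17}{32}+\frac{15}{256}\lambda_s^{-s}\leq\lambda_s.
\end{equation}

Fix an $s$-spreading measure $\mu$ and an integer $N\geq0$. Let $z_{m,v}$, for $1\leq m\leq k$ and $v\in X^\ast$ with $|v|\leq N$, be independent random automorphisms with distribution $\mu$. We call $|v|$ the \emph{depth} of $z_{m,v}$. Define $\mathbf{g}=(g_1,\ldots,g_k)$ by
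\begin{equation}\label{RandomEq}
g_m=h_{m,N}\cdots h_{m,1}h_{m,0},\qquad h_{m,r}=\prod_{v\in X^r}v\ast z_{m,v}.
\end{equation}
The factors of $h_{m,r}$ commute, and $h_{m,r}$ fixes level $r+s$ pointwise.

Let $w=x_{m_1}^{\epsilon_1}\cdots x_{m_\ell}^{\epsilon_\ell}\in F_k$ be a reduced word, with $\ell\geq1$ and $\epsilon_i=\pm1$. Choose $\xi_0\in X^{N+s+1}$ uniformly and independently of the $z_{m,v}$. For $1\leq i\leq\ell$, let $\xi_i$ be the image of $\xi_{i-1}$ under $g_{m_i}^{\epsilon_i}$. Put $\eta_i=\xi_{i-1}$ if $\epsilon_i=1$, and $\eta_i=\xi_i$ if $\epsilon_i=-1$. Thus the $i$th step of the trajectory crosses the edge from $\eta_i$ to $\eta_i^{g_{m_i}}$ of the Schreier graph, in one direction or the other. For $0\leq t\leq N+s+1$, define a colouring $\kappa_t$ of $\{1,\ldots,\ell\}$ by
\[
\kappa_t(i)=(m_i,\eta_i|_t).
\]
Then $\kappa_{t+1}$ refines $\kappa_t$.

For $0\leq r\leq N$, let $\mathcal{F}_r$ be the $\sigma$-algebra generated by $\xi_0|_{r+s}$ and the variables of depth less than $r$. These variables determine the action of each $g_m$ on level $r+s$. Hence the vertices $\xi_i|_{r+s}$ and the colourings $\kappa_r$ and $\kappa_{r+s}$ are $\mathcal{F}_r$-measurable.

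\begin{lem}\label{SplitLem}
Let $0\leq r\leq N$, let $t=r+s$, and let $0\leq i<j\leq\ell$. On the event that $\{i+1,\ldots,j\}$ is not saturated for $\kappa_r$,
\[
\mathbb{P}\big(\xi_i|_{t+1}=\xi_j|_{t+1}\;\big|\;\mathcal{F}_r\big)\leq\tfrac12.
\]
\end{lem}

\begin{proof}
Condition on $\mathcal{F}_r$. On level $t+1$, the element $g_m$ acts as $h_{m,r}$ followed by the known automorphism $h_{m,r-1}\cdots h_{m,0}$. So the $\nu$th letter of $w$ induces a bijection $\beta_\nu$ from the children of $\xi_{\nu-1}|_t$ to the children of $\xi_\nu|_t$, and $\beta_\nu$ depends only on the variable $z_{m,v}$ with $(m,v)=\kappa_r(\nu)$.

For any values of the variables of depth $r$, the vertex $\xi_0|_{t+1}$ is a uniformly random child of $\xi_0|_t$. Applying $\beta_1,\ldots,\beta_i$, we see that $\xi_i|_{t+1}$ is a uniformly random child of $\xi_i|_t$. Thus $\xi_i|_{t+1}$ is independent of the variables of depth $r$.

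By hypothesis, some colour $(m,v)$ of $\kappa_r$ occurs at exactly one position $\nu\in\{i+1,\ldots,j\}$. Condition further on $\xi_i|_{t+1}$ and on all variables of depth $r$ except $z_{m,v}$. By the previous paragraph, $z_{m,v}$ still has distribution $\mu$. All of $\beta_{i+1},\ldots,\beta_j$ except $\beta_\nu$ are now determined, so $\xi_j|_{t+1}=\xi_i|_{t+1}$ holds if and only if $\beta_\nu$ sends one specified vertex to another. Whatever the sign of $\epsilon_\nu$, this is a condition of the form $u^{z_{m,v}}=u'$ with $u,u'\in X^{s+1}$. It has probability at most $1/2$.
\end{proof}

\begin{propn}\label{DecayProp}
For $0\leq t\leq N+s+1$ we have $\mathbb{E}[\En(\kappa_t)]\leq\ell\lambda_s^{t-s}$. Moreover
\begin{equation}\label{MoveEq}
\mathbb{P}\big(\xi_0^{w(\mathbf{g})}\neq\xi_0\big)\geq\frac12\Big(1-\frac{\ell^4\lambda_s^{N-s}}{8}\Big).
\end{equation}
\end{propn}

\begin{proof}
Let $0\leq r\leq N$ and $t=r+s$, and condition on $\mathcal{F}_r$. Let $(i,j)$ be a link of $\kappa_t$, so that $m_i=m_j$. Put $j^\ast=j$ if $\epsilon_i=\epsilon_j$, and $j^\ast=j-1$ otherwise. Since $w$ is reduced, $j^\ast>i$. If $\epsilon_i=-1$ then $(\xi_i,\xi_{j^\ast})=(\eta_i,\eta_j)$, while if $\epsilon_i=1$ then $(\xi_i,\xi_{j^\ast})$ is the image of $(\eta_i,\eta_j)$ under $g_{m_i}$. In both cases, the link is cut by $\kappa_{t+1}$ if and only if
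\[
\xi_i|_{t+1}\neq\xi_{j^\ast}|_{t+1}.
\]

Call the link \emph{blocked} if the interval $\{i+1,\ldots,j^\ast\}$ is saturated for $\kappa_r$. This interval has at most $j-i$ elements, and distinct links give intervals with distinct left ends. By Lemma \ref{SatLem}(ii), the blocked links have total weight at most $\En(\kappa_r)/8$. By Lemma \ref{SplitLem}, every other link is cut with probability at least $1/2$. Lemma \ref{CutLem} now gives
\begin{align*}
\mathbb{E}\big[\En(\kappa_{t+1})\;\big|\;\mathcal{F}_r\big]
&\leq\En(\kappa_t)-\frac{15}{32}\Big(\En(\kappa_t)-\frac18\En(\kappa_r)\Big)\\
&=\frac{17}{32}\En(\kappa_t)+\frac{15}{256}\En(\kappa_{t-s}).
\end{align*}
The first assertion holds for $t\leq s$, because $\En(\kappa_t)\leq\ell$. It follows for all $t$ by taking expectations and using induction and (\ref{LambdaEq}).

By Lemma \ref{SatLem}(i) and Markov's inequality, $\{1,\ldots,\ell\}$ is saturated for $\kappa_N$ with probability at most $\ell^4\lambda_s^{N-s}/8$. Applying Lemma \ref{SplitLem} with $r=N$, $i=0$ and $j=\ell$ gives (\ref{MoveEq}).
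\end{proof}

\begin{coroll}\label{GrowthCor}
Let $\Gamma\leq\Aut(\T)$ be generated by the finite set $S$, and let $\mu$ be $s$-spreading. Suppose there are $C>0$ and $\rho>1$ such that, for all $v\in X^\ast$ and $z\in\supp(\mu)$, we have $v\ast z\in\Gamma$ and $|v\ast z|_S\leq C\rho^{|v|}$. Then $\Gamma$ is lawless and
\[
\A_\Gamma^S(n)\ll n^{1+4\log\rho/\log(1/\lambda_s)}.
\]
\end{coroll}

\begin{proof}
Let $w$ have length $\ell\geq1$, and take $N=s+\lceil4\log\ell/\log(1/\lambda_s)\rceil$. Then $\ell^4\lambda_s^{N-s}\leq1$, so by (\ref{MoveEq}) we may fix values of $\xi_0$ and the $z_{m,v}$ for which $\xi_\ell\neq\xi_0$.

In (\ref{RandomEq}), the factors applied before $h_{m,r}$ fix level $r$. So the image of a vertex $\eta$ under $g_m$ depends only on those $z_{m,v}$ for which $v$ is a prefix of $\eta$. We may therefore replace $z_{m,v}$ by the identity whenever $(m,v)$ is not a value of $\kappa_{|v|}$, without changing the trajectory $\xi_0,\ldots,\xi_\ell$. The resulting tuple lies in $\Gamma^k$ and $w$ does not vanish on it. Altogether it involves at most $\ell$ nontrivial factors of each depth. Hence
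\[
\chi_\Gamma^S(w)\leq C\ell\sum_{r=0}^N\rho^r\ll\ell\rho^N\ll\ell^{1+4\log\rho/\log(1/\lambda_s)}.\qedhere
\]
\end{proof}

\section{Grigorchuk's group and regular branch groups}\label{GrigSect}

Let $X=\{0,1\}$ and write $(g,h)$ for $(0\ast g)(1\ast h)$. The first Grigorchuk group $\Gamma$ is generated by the set $S=\{a,b,c,d\}$ of involutions, where $a$ changes the first letter of a word and
\[
b=(a,c),\qquad c=(a,d),\qquad d=(e,b).
\]
Since $(ad)^2=(b,b)$, we have $(ad)^4=e$. Put $y=abab=(ca,ac)$. The following estimate is a standard use of Lysenok's substitution \cite{Lys}; we give the details.

\begin{lem}\label{GrigLem}
For all $v\in X^\ast$, we have $v\ast y\in\Gamma$ and $|v\ast y|_S\leq2^{|v|+3}$.
\end{lem}

\begin{proof}
Let $P$ be the free product of four groups of order two, generated by $a,b,c,d$, and let $u\mapsto\bar u$ be the natural map $P\to\Gamma$. Define homomorphisms $\sigma:P\to P$ and $\theta:P\to\Gamma$ by
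\[
\sigma:(a,b,c,d)\mapsto(aca,d,b,c),\qquad\theta:(a,b,c,d)\mapsto(d,e,a,a).
\]
Checking on generators, we find that
\begin{equation}\label{SigmaEq}
\overline{\sigma(u)}=(\theta(u),\bar u)\quad\text{for all }u\in P.
\end{equation}
The image of $\theta\circ\sigma$ is generated by the involutions $dad$ and $a$, which commute because $(ad)^4=e$. So $\theta\circ\sigma$ kills every square. As also $\theta(abab)=d^2=e$, it follows that $\theta$ kills $\sigma^n(abab)$ for all $n\geq0$.

Define words $u_v$ by $u_\emptyset=abab$, $u_{1v}=\sigma(u_v)$ and $u_{0v}=a\sigma(u_v)a$. Each $u_v$ is conjugate in $P$ to $\sigma^{|v|}(abab)$, so $\theta(u_v)=e$. By (\ref{SigmaEq}) and induction, $\bar u_v=v\ast y$. If the word $u_v$ has $A$ letters equal to $a$ and $B$ other letters, then the corresponding numbers for $u_{0v}$ and $u_{1v}$ are at most $2A+2$ and $A+B$. By induction $A,B\leq2^{|v|+2}-2$.
\end{proof}

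\begin{proof}[Proof of Theorem \ref{GrigThm}]
The element $y=(ca,ac)$ fixes level $1$ pointwise and moves every vertex of level $2$. Hence the uniform measure on $\{e,y\}$ is $1$-spreading. By Lemma \ref{GrigLem}, Corollary \ref{GrowthCor} applies with $\rho=2$ and $\lambda_1=5/8$. Finally $\alpha<7$, because $(8/5)^6>2^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BranchThm}]
Let $K$ be as in the definition of a regular branch group. It has a finite generating set $S'$. For each $x\in X$, the map $z\mapsto x\ast z$ is an endomorphism of $K$. So there exists $\rho>1$ such that $|v\ast z|_{S'}\leq\rho^{|v|}|z|_{S'}$ for all $z\in K$ and $v\in X^\ast$. Also $|z|_S\ll|z|_{S'}$ on $K$.

Choose $t$ with $|X|^t>|\Gamma:K|$. Since $\Gamma$ is transitive on $X^t$, every $K$-orbit on $X^t$ has at least $|X|^t/|\Gamma:K|>1$ points. Let $\mu$ be the uniform measure on a transversal in $K$ to the kernel of the action of $K$ on $X^t$. A $\mu$-random element sends each $u\in X^t$ to a uniformly random point of its $K$-orbit. Thus, if we regard $\Gamma$ as a group of automorphisms of the tree over the alphabet $X^t$, then $\mu$ is $0$-spreading. Apply Corollary \ref{GrowthCor}, with $\rho^t$ in place of $\rho$.
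\end{proof}

\section{Iterated wreath products}\label{WreathSect}

In this section $X=\mathbb{Z}/p\mathbb{Z}$, and $\mu$ is the uniform measure on the $p$ automorphisms which add a constant to the first letter of a word. This measure is $0$-spreading. For $N=n-1$, every element of $W_n(p)$ has exactly one expression as a product of the form (\ref{RandomEq}). So $g_1,\ldots,g_k$ are independent uniformly random elements of $W_n(p)$.

\begin{proof}[Proof of Theorem \ref{LawThm}]
If $w$ is a law for $W_n(p)$ of length $\ell$, then the left-hand side of (\ref{MoveEq}) is zero. Hence $\ell^4\geq8(5/3)^{n-1}>(5/3)^n$.
\end{proof}

For a vertex $u$ of level $t\leq n$, the section of $w(\mathbf{g})$ at $u$ is a word in the sections of the $g_m$ at level $t$. Namely, if the variable $x_{(m,v)}$ stands for the section of $g_m$ at $v$, this word is
\[
w_u=x_{\kappa_t(1)}^{\epsilon_1}\cdots x_{\kappa_t(\ell)}^{\epsilon_\ell},
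\]
where $\kappa_t$ is computed from a trajectory with $\xi_0|_t=u$. The word $w_u$ is reduced, because $w$ is. It depends only on $w$, on $u$, and on the action of $\mathbf{g}$ on level $t$.

\begin{rmrk}\label{ConjRmrk}
\normalfont
If some variable occurs twice in $w_u$, then $\En(\kappa_t)\geq\ell^{-4}$. For a uniformly random $u\in X^t$, Proposition \ref{DecayProp} bounds the probability of this by $\ell^5(3/5)^t$. So for $\ell\geq2$ and $t\geq12\log\ell$ (natural logarithm), with probability at least $1/2$ there is a vertex $u$ of level $t$ for which the letters of $w_u$ are all distinct. For $p=2$ this is the conjecture stated, in terms of a toy genetics model, in \cite[Section 5]{GHSSV}.
\end{rmrk}

To pass from one word to all short words we use many disjoint trajectories and a union bound, as is done for symmetric groups in \cite{GHSSV}.

\begin{proof}[Proof of Theorem \ref{GirthThm}]
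Let $L=2^{n/9}$ and $t=\lfloor3n/8\rfloor$, and let $w$ be a reduced word of length $1\leq\ell\leq L$. Condition on the action of $\mathbf{g}$ on level $t$. The sections of the $g_m$ at level $t$ are then independent uniformly random elements of $W_{n-t}(p)$.

For each position $i$, the map sending the starting vertex $u$ to $\eta_i|_t$ is a permutation of $X^t$. So each variable occurs in $w_u$ for at most $\ell$ vertices $u$. Consequently each $w_u$ shares a variable with $w_{u'}$ for at most $\ell^2$ vertices $u'$, including $u$ itself. Choosing greedily, we find at least $p^t/\ell^2\geq2^t/L^2$ vertices whose words involve pairwise disjoint sets of variables.

Since $2^{4/9}<(5/3)^{5/8}$, we have $L^4(3/5)^{n-t-1}\leq4$ for large $n$. By (\ref{MoveEq}), applied to $W_{n-t}(p)$, each of the chosen words then vanishes with probability at most $3/4$. These events are independent, and all of them occur if $w(\mathbf{g})=e$. Summing over $w$, the probability of a relation of length at most $L$ is at most
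\[
(2k+1)^L(3/4)^{2^t/L^2}.
\]
This tends to zero, because $2^t/L^3\geq2^{n/24-1}\to\infty$.
\end{proof}

\section{Groups of prescribed lawlessness growth}\label{SpecSect}

We now prove Theorem \ref{SpecThm}. Fix $p$ and $f$ as in its statement, and take $k=2$. We first need finite $p$-groups which have no law much shorter than their exponent. They are supplied by a classical computation with the Magnus embedding.

\begin{lem}\label{DeltaLem}
For each $m\geq0$ there is a finite $p$-group $\Delta_m=\langle a,b\rangle$ such that:
\begin{itemize}
\item[(i)] $a^{p^2}=b^{p^2}=e$, and the exponent of $\Delta_m$ divides $p^{m+2}$;
\item[(ii)] $w([a,b],[a^2,b])\neq e$ whenever $1\neq w\in F_2$ and $|w|<p^m$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Lambda=\langle a\rangle\ast\langle b\rangle$, with both factors of order $p^2$. The kernel $\Lambda_0$ of $\Lambda\to\langle a\rangle\times\langle b\rangle$ is free on the commutators $[a^i,b^j]$ with $0<i,j<p^2$ \cite[I.1.3]{Serre}. List these as $y_1=[a,b]$, $y_2=[a^2,b]$, $y_3,\ldots$. Let $J$ be the augmentation ideal of $\mathbb{F}_p\Lambda_0$, and let $D=\Lambda_0\cap(1+J^{p^m})$. Then $D$ is characteristic in $\Lambda_0$, hence normal in $\Lambda$. The quotient $\Lambda_0/D$ embeds in $1+J/J^{p^m}$, which is a finite group of exponent dividing $p^m$. So $\Delta_m=\Lambda/D$ is a finite $p$-group satisfying (i).

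For (ii), write $w(y_1,y_2)=y_{i_1}^{n_1}\cdots y_{i_r}^{n_r}$, with $n_j\neq0$ and adjacent indices distinct. Write $n_j=d_jn_j'$, where $d_j$ is a power of $p$ and $p\nmid n_j'$. The assignment $y_i\mapsto1+u_i$ maps $\mathbb{F}_p\Lambda_0$ to the algebra of power series over $\mathbb{F}_p$ in noncommuting variables $u_i$. It sends $J^{p^m}$ to series with no terms of degree less than $p^m$. Now
\[
(1+u_i)^{n_j}=1+n_j'u_i^{d_j}+\text{higher powers of }u_i.
\]
The monomial $u_{i_1}^{d_1}\cdots u_{i_r}^{d_r}$ has $r$ syllables, so it can arise in the image of $w(y_1,y_2)$ only by taking its $j$th syllable from the $j$th factor. Its coefficient is therefore $n_1'\cdots n_r'\neq0$. Its degree is at most $|w|<p^m$, so $w(y_1,y_2)\notin D$.
\end{proof}

We next choose a group $Q$ with finite generating set $T$, and quotients $Q_j$ of $Q$ for $j\geq0$, according to the two cases of Theorem \ref{SpecThm}.
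\begin{itemize}
\item[(i)] $Q=\mathbb{Z}$, $T=\{1\}$ and $Q_j=\mathbb{Z}/p^{j+1}\mathbb{Z}$.
\item[(ii)] $Q$ is an infinite group whose exponent is a power of $p$, $|T|=2$, and $Q_j=Q$. Such a group exists by \cite{Adian} for odd $p$ and by \cite{Ivanov} for $p=2$.
\end{itemize}
We write these groups multiplicatively. In both cases $Q$ satisfies a law, $Q$ embeds diagonally in $\prod_jQ_j$, and $Q_j$ has an element $q_j$ of word length exactly $2^j$ with respect to $T$.

For $j\geq0$, let $m(j)$ be the least $m\geq0$ such that $f(p^m)>2^j$. It exists because $f$ is unbounded, and it is nondecreasing in $j$. Let $\Omega_j=\Delta_{m(j)}\times Q_j$. Define permutations $\hat a$, $\hat b$ and $\hat t$ (for $t\in T$) of $\bigsqcup_j\Omega_j$, acting on $\Omega_j$ by
\[
\hat a:(\delta,e)\mapsto(\delta a,e),\qquad
\hat b:(\delta,q_j)\mapsto(\delta b,q_j),\qquad
\hat t:(\delta,q)\mapsto(\delta,qt),
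\]
where $\hat a$ and $\hat b$ fix all other points. Let $S$ be the set of these permutations and let $\Gamma=\langle S\rangle$.

The action on second coordinates gives an epimorphism $\Gamma\to Q$; let $B$ be its kernel. An element $g\in B$ acts on each fibre $\Delta_{m(j)}\times\{q\}$ as right multiplication by some $g[j,q]\in\Delta_{m(j)}$. The maps $g\mapsto g[j,q]$ are homomorphisms on $B$, and their kernels intersect trivially.

\begin{lem}\label{LocalLem}
Suppose $2^j>2R$ and $q\in Q_j$. Then the elements $g[j,q]$, for $g\in B$ with $|g|_S\leq R$, either all lie in $\langle a\rangle$ or all lie in $\langle b\rangle$.
\end{lem}

\begin{proof}
Apply a word of length at most $R$ to $(\delta,q)$, one letter at a time. The second coordinate stays in the ball of radius $R$ about $q$ in the Cayley graph of $Q_j$. This ball contains at most one of $e$ and $q_j$.
\end{proof}

\begin{propn}\label{StructProp}
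The group $B$ is a locally finite $p$-group.
\end{propn}

\begin{proof}
Let $H\leq B$ be generated by finitely many elements, each of length at most $R$. By Lemma \ref{LocalLem}, the image of $H$ under $g\mapsto g[j,q]$ has order at most $p^2$ unless $2^j\leq2R$. So all these images are $p$-groups of bounded order. A finitely generated group has only finitely many subgroups of any given finite index. Hence $H$ embeds in a product of finitely many finite $p$-groups.
\end{proof}

\begin{propn}\label{UpperProp}
The group $\Gamma$ is lawless, and $\A_\Gamma^S(n)\leq36f(n)$ for all $n$.
\end{propn}

\begin{proof}
Let $j\geq0$ be minimal with $2^j\geq f(n)$. Then $f(p^{m(j)})>f(n)$, so $p^{m(j)}>n$. Let $\tau$ be a product of $2^j$ elements $\hat t^{\pm1}$ which maps to $q_j$ in $Q_j$, and put $b'=\tau\hat b\tau^{-1}\in B$. Then $\hat a[j,e]=a$ and $b'[j,e]=b$. By Lemma \ref{DeltaLem}(ii), no nontrivial word of length at most $n$ vanishes on the pair $[\hat a,b'],[\hat a^2,b']$. The total length of this pair is at most
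\[
6+4(2^{j+1}+1)\leq18\cdot2^j\leq36f(n).\qedhere
\]
\end{proof}

\begin{propn}\label{LowerProp}
We have $f\preceq\A_\Gamma^S$.
\end{propn}

\begin{proof}
Let $v\in F_2$ be a law for $Q$. Since $F_2$ has no nontrivial abelian normal subgroup, $v$ has a conjugate $v'$ with $u=[v,v']\neq1$. Let $C=\max\{|v|,|v'|\}$ and $w_j=u^{p^{m(j)+2}}\neq1$. We claim that $\chi_\Gamma^S(w_j)\geq2^j/C$.

Suppose $|g|_S+|h|_S<2^j/C$. Then $v(g,h)$ and $v'(g,h)$ lie in $B$ and have length less than $2^j$. For $i>j$, Lemma \ref{LocalLem} shows that $u(g,h)[i,q]=e$ for every $q\in Q_i$. For $i\leq j$, the exponent of $\Delta_{m(i)}$ divides $p^{m(j)+2}$. So $w_j(g,h)$ acts trivially on every fibre, which proves the claim.

Now let $n\in\mathbb{N}$. Since $\A_\Gamma^S\geq1$, we may assume $f(n)\geq2$. Choose $j\geq0$ with $2^j<f(n)\leq2^{j+1}$, and $m\geq0$ with $n\leq p^m<pn$. Then $f(p^m)>2^j$, so $m(j)\leq m$ and $|w_j|\leq p^3|u|n$. Therefore
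\[
\A_\Gamma^S(p^3|u|n)\geq2^j/C\geq f(n)/(2C).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{SpecThm}]
By Propositions \ref{UpperProp} and \ref{LowerProp}, $\A_\Gamma^S\approx f$. By Proposition \ref{StructProp}, $\Gamma$ has a locally finite normal $p$-subgroup with quotient $Q$. So $\Gamma$ is elementary amenable in case (i), and a torsion $p$-group in case (ii). In case (i), the permutation group induced by $\Gamma$ on $\Omega_j$ is contained in the finite $p$-group $\Delta_{m(j)}\wr Q_j$, and these actions separate the elements of $\Gamma$.
\end{proof}

\section{Open questions}

Theorem \ref{GrigThm} does not determine the degree of growth, and we have no reason to think that our exponent is optimal.

\begin{qu}
For the first Grigorchuk group, does $\log\A_\Gamma^S(n)/\log n$ converge? If so, what is the limit?
\end{qu}

Likewise, Theorem \ref{LawThm} answers \cite[Question 10.3]{Brad} only up to the base of the exponential: the length of the shortest law for $W_n(2)$ lies between $(5/3)^{n/4}$ and $2^n$.

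\begin{qu}
Is there $\varepsilon>0$ such that $W_n(2)$ has a law of length $O((2-\varepsilon)^n)$?
\end{qu}

Finally, our construction treats residual finiteness and torsion separately. As noted in \cite{Pet,BW}, the solution of the restricted Burnside problem limits how slowly the orders of elements can grow in an infinite residually finite $p$-group. So power words alone cannot give arbitrarily fast lawlessness growth in that class.

\begin{qu}
Which functions are equivalent to the lawlessness growth of a finitely generated group which is both residually finite and torsion?
\end{qu}

\begin{thebibliography}{99}

\bibitem{AV} M. Ab\'ert and B. Vir\'ag, Dimension and randomness in groups acting on rooted trees, \emph{J. Amer. Math. Soc.} 18 (2005), 157--192.

\bibitem{Adian} S.I. Adian, \emph{The Burnside problem and identities in groups}, Springer, 1979.

\bibitem{Brad} H. Bradford, Quantifying lawlessness in finitely generated groups, arXiv:2112.08875.

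\bibitem{BW} H. Bradford and J. Willis, Groups of arbitrary lawlessness growth, arXiv:2503.23582.

\bibitem{BZ} J. Brieussel and T. Zheng, Speed of random walks, isoperimetry and compression of finitely generated groups, \emph{Ann. of Math.} 193 (2021), 1--105.

\bibitem{GHSSV} A. Gamburd, S. Hoory, M. Shahshahani, A. Shalev and B. Vir\'ag, On the girth of random Cayley graphs, \emph{Random Structures Algorithms} 35 (2009), 100--117; arXiv:0707.1833.

\bibitem{Grig} R.I. Grigorchuk, Just infinite branch groups, in \emph{New horizons in pro-$p$ groups}, Progr. Math. 184, Birkh\"auser, 2000, 121--179.

\bibitem{Ivanov} S.V. Ivanov, The free Burnside groups of sufficiently large exponents, \emph{Internat. J. Algebra Comput.} 4 (1994), 1--308.

\bibitem{Lys} I.G. Lysenok, A set of defining relations for the Grigorchuk group, \emph{Mat. Zametki} 38 (1985), 503--516.

\bibitem{Neu} B.H. Neumann, Some remarks on infinite groups, \emph{J. London Math. Soc.} 12 (1937), 120--127.

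\bibitem{Pet} J.M. Petschick, Groups of small period growth, arXiv:2201.04525.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
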